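# The Wiener Test for Nonlinear Higher Order Elliptic Equations

Claude

*Autonomous unpublished manuscript*

**1. Introduction.** By Wiener's theorem [W], a boundary point is regular for the Laplacian exactly when the complement of the domain is not thin there. For second order equations this depends neither on smoothness nor on linearity. Measurable coefficients were treated in [LSW]. For equations of $p$-Laplace type, sufficiency was proved in [M2], and necessity in [LM] for $p>n-1$ and in [KM] for all $p$.

For equations of order $2m>2$ there is no maximum principle. Maz'ya [M3] obtained the test for all linear operators with real constant coefficients when $n=2m$, and under a weighted positivity hypothesis when $n>2m$. Continuity of derivatives of polyharmonic functions is studied in [MM], and Li [Li] has recently shown that the test fails for $(-\Delta)^m$ in high dimensions. All these results are linear. For nonlinear higher order equations, interior estimates in the case $mp=n$ go back to [F] and [Wd], and conditions for boundary regularity of certain equations were given in [S]. The potential theory of the spaces $W^{m,p}$ offers a natural notion of thinness for every $m$ and $p$ (see [AH]). To my knowledge, it has not been shown to characterize regular points for any nonlinear equation with $m>1$.

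In this paper we prove such a characterization for the operators
$$\mathcal Lu=(-1)^m\operatorname{div}^mA(x,\nabla_mu),\qquad \langle\mathcal Lu,\phi\rangle=\int A(x,\nabla_mu)\cdot\nabla_m\phi\,dx .$$
Functions are real, and $\nabla_ju$ is the symmetric tensor of derivatives of order $j$. The ball of radius $\rho$ about the origin $O$ is $B_\rho$, and $1<p<\infty$, $p'=p/(p-1)$.

We assume that $A$ is a Carathéodory function with
$$|A(x,\xi)|\le\Lambda|\xi|^{p-1},\qquad A(x,\xi)\cdot\xi\ge Q(x,\xi).\tag{1}$$
Here $Q$ is measurable in $x$, positively homogeneous of degree $p$ in $\xi$, and satisfies
$$|Q(x,\xi)-Q(x,\xi')|\le\Lambda(|\xi|+|\xi'|)^{p-1}|\xi-\xi'|,\qquad \int Q(x,\nabla_m\phi)\,dx\ge\frac1\Lambda\int|\nabla_m\phi|^pdx\tag{2}$$
for all $\phi\in C_0^\infty(\mathbf R^n)$. We also assume that $\langle\mathcal Lu-\mathcal Lv,u-v\rangle>0$ for distinct compactly supported $u,v\in W^{m,p}(\mathbf R^n)$. Examples are
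$$(-1)^m\operatorname{div}^m(|\nabla_mu|^{p-2}\nabla_mu),\qquad \Delta(|\Delta u|^{p-2}\Delta u),$$
and all coercive linear operators of the above form with bounded measurable coefficients, symmetric or not.

Let $\Omega$ be a bounded open set with $O\in\partial\Omega$. Elements of $\mathring W^{m,p}(\Omega)$ are extended by zero. By the Browder–Minty theorem, the problem
$$\mathcal Lu=f\ \text{ in }\Omega,\qquad u-g\in\mathring W^{m,p}(\Omega),\qquad f\in L^\infty(\Omega),\quad g\in C_0^\infty(\mathbf R^n),\tag{3}$$
has a unique solution. The point $O$ is *regular* if, for all $f$ and $g$,
$$\operatorname*{ess\,lim}_{\Omega\ni x\to O}u(x)=g(O).\tag{4}$$
For $mp>n$ every point is regular by Sobolev's theorem, so let $mp\le n$. Wiener's condition is
$$\int_0^1\left(\frac{C_{m,p}(\bar B_\rho\setminus\Omega)}{\rho^{\,n-mp}}\right)^{1/(p-1)}\frac{d\rho}\rho=\infty .\tag{5}$$
The Bessel capacity $C_{m,p}(K)$ of a compact set is equivalent to the infimum of $\|\phi\|^p_{W^{m,p}}$ over $\phi\in C_0^\infty(\mathbf R^n)$ equal to $1$ near $K$ [AH, §3.3].

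We say that *the Wiener test holds for $\mathcal L$* if, for every $\Omega$, the following are equivalent:

- (a) condition (5);
- (b) $O$ is regular;
- (c) (4) holds whenever $f=0$;
- (d) (4) holds whenever $g=0$ and $f\in C_0^\infty(\Omega)$.

Property (c) is the classical notion of regularity, and (d) is the one used in [M3].

**Theorem 1.** *If $mp=n$, the Wiener test holds for every operator $\mathcal L$. More generally, it holds if $n-\varepsilon\le mp\le n$, where $\varepsilon=\varepsilon(n,m,\Lambda)>0$.*

For $p=2$ this gives the Littman–Stampacchia–Weinberger theorem for equations of order $n$. When $m>1$, the exponent $p=n/m$ is the only one for which the whole class can be covered.

**Theorem 2.** *Let $m\ge2$ and $mp<n$. There is a bounded, measurable, symmetric, uniformly positive matrix $S(x)$ such that the centre of the flat face of a half-ball is irregular for $A(x,\xi)=(S(x)\xi\cdot\xi)^{(p-2)/2}S(x)\xi$.*

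Away from the critical exponent, some further structure is therefore needed. Let $n>2m$, let $L_0=(-1)^m\operatorname{div}^m(A_0\nabla_m)$ be elliptic with a constant symmetric matrix $A_0$, and let $F$ be its homogeneous fundamental solution. Following [M3], we call $L_0$ *positive with the weight $F$* if
$$\int L_0\phi\cdot\phi F\,dx\ge c\sum_{j=1}^m\int|\nabla_j\phi|^2|x|^{2j-n}dx,\qquad\phi\in C_0^\infty(\mathbf R^n\setminus O).\tag{6}$$

**Theorem 3.** *Let $L_0$ satisfy (6). There is $\varepsilon>0$, depending only on $n$, $m$ and $A_0$, such that the Wiener test holds for $\mathcal L$ whenever $|p-2|\le\varepsilon$ and, for $x$ near $O$,*
$$\big|A(x,\xi)-|\xi|^{p-2}A_0\xi\big|\le\varepsilon|\xi|^{p-1}.\tag{7}$$

The operator $(-\Delta)^m$ satisfies (6) for $n=2m+1$, $2m+2$, and also for $m=2$, $n=7$ (see [M3]). Thus the test holds for $\Delta(|\Delta u|^{p-2}\Delta u)$ when $p$ is near $2$ and $n=5,6,7$, and in every dimension when $p\le n/2$ is near $n/2$. By [Li], hypothesis (6) cannot be dropped. For bounded $\Omega$, the two main theorems of [M3] are the cases $p=2$, $A=A_0\xi$ of Theorems 1 and 3.

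The points of a set at which it is $(m,p)$-thin form a set of zero capacity [HW]. This gives the Kellogg property.

**Corollary 1.** *For the operators of Theorem 1, and for those of Theorem 3 when (7) holds for all $x$, the set of irregular points of $\partial\Omega$ depends only on $m$ and $p$ and has zero capacity $C_{m,p}$.*

Sufficiency of (5) comes from a pointwise estimate. Put
$$\delta=n-mp,\qquad \|v\|_{(R)}=\sum_{j=0}^mR^{j-n/p}\|\nabla_jv\|_{L^p(B_{3R})},$$
$$\gamma(\rho)=\rho^{-\delta}\inf\Big\{\int|\nabla_m\phi|^pdx:\ \phi\in C_0^\infty(B_{2\rho}),\ \phi=1\text{ near }\bar B_\rho\setminus\Omega\Big\}.$$
The function $\gamma$ is bounded. By Friedrichs' inequality, $\gamma(\rho)\ge c\rho^{-\delta}C_{m,p}(\bar B_\rho\setminus\Omega)$ for $\rho\le1$.

**Theorem 4.** *Let $\mathcal L$ be as in Theorem 1, or as in Theorem 3 with (7) valid in $B_{3R}$. Let $u\in W^{m,p}(B_{3R})$ satisfy $\mathcal Lu=f$ in $\Omega\cap B_{3R}$, and let $\phi\,(u-g)\in\mathring W^{m,p}(\Omega)$ for all $\phi\in C_0^\infty(B_{3R})$. Then, for $0<\rho\le R$,*
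$$\operatorname*{ess\,sup}_{B_\rho}|u-g|^{p'}+\int_0^\rho\Big(r^{-\delta}\!\int_{B_r}|\nabla_m(u-g)|^pdx\Big)^{\frac1{p-1}}\frac{dr}r\le CM_R^{p'}\exp\Big(-c\int_\rho^R\gamma(r)^{\frac1{p-1}}\frac{dr}r\Big),\tag{8}$$
*where $M_R=\|u-g\|_{(R)}+R^m\|\nabla_mg\|_\infty+R^{mp'}\|f\|_\infty^{1/(p-1)}$. The constants do not depend on $\Omega$, $R$, $u$, $f$, $g$.*

The second term in (8) is the Wolff potential of the energy. It replaces the weighted Dirichlet integral of [M3]. To estimate it, we follow a mean value $a$ of the solution from one scale to the next and show that, on average, $|a|^{p'}$ decreases at a rate comparable to the integrand. This requires estimates below the energy exponent. We obtain them from the commutator estimate of Iwaniec and Sbordone [IS] (see also [RW]), which was applied to the $p$-Laplacian with rough data in [GIS].

**2. Weighted inequalities.** We call the settings of Theorems 1 and 3 Case I and Case II. We use the notation
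$$t=\log\frac1{|x|},\qquad d\sigma=\frac{dx}{|x|^n},\qquad D_j=|x|^j\nabla_j,\qquad\omega=\omega(t)=\frac1{\cosh\kappa t},$$
and $\|\cdot\|_r$ is the norm in $L^r(d\sigma)$. Fix $\chi\in C_0^\infty(B_2)$ equal to $1$ on $B_{3/2}$, and put $\chi_s(x)=\chi(e^sx)$. With an exponent $\ell>n/m$ we associate
$$q=(p-1)\ell'\in(1,p),\qquad w=\omega^{1/(p-1)},\qquad[U]=\big\||x|^\delta\omega^{-1}U\big\|_\ell .$$

In Case I we shall first choose $\kappa$ small, then $\ell$ close to $n/m$, and finally $\varepsilon\le\kappa/2$. Note that $p-q=(\ell-p)/(\ell-1)$. In Case II we take $\kappa=1/8$ and $\ell=n+1$, and we assume $|\delta-\delta_0|\le1/8$, where $\delta_0=n-2m$.

In Sections 2–6 the constants $c,C$ depend on $n,m,\kappa,\ell$ and on $\Lambda$ (Case I) or $A_0$ (Case II). They are uniform for $p$ close to $n/m$ or to $2$, respectively. Constants $C_0$ do not depend on $\kappa$ and $\ell$.

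Our mean values are
$$a_\phi(s)=\int\phi(e^{-s}x)\,\mathfrak m(x)\,d\sigma,\qquad\text{where}\quad\int\mathfrak m\,d\sigma=1,\quad|\mathfrak m|\le C\omega .$$
In Case II we take $\mathfrak m=|x|^nL_0(F(1-\chi))$, which is supported in $B_2\setminus B_1$. In Case I we put
$$c_*=\int_{\mathbf R}w^qdt,\qquad\Theta(\tau)=\frac1{c_*}\int_{-\infty}^\tau w^qdt,\qquad\mathfrak m=\frac{r\,\partial_r^m\big(r^{m-1}\Theta(\log r)\big)}{(m-1)!\,|S^{n-1}|},\quad r=|x|.$$
In both cases $a_\phi(s)$ is a continuous functional on the functions $\phi\in W^{m,p}$ supported in a fixed ball. In Case I this follows from Sobolev's theorem and $\delta\le\kappa/2$.

Let $k=(-1)^m(x/|x|)^{\otimes m}/\big((m-1)!\,|S^{n-1}|\big)$. Integration by parts along rays gives, in Case I,
$$\phi(O)=\int D_m\phi\cdot k\,d\sigma,\qquad a_\phi(s)=\int\Theta(s-t)\,D_m\phi\cdot k\,d\sigma\tag{9}$$
for $\phi\in C_0^\infty$. The second formula extends by continuity to compactly supported $\phi\in W^{m,p}$.

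A positive radial weight $W$ is *admissible* if
$$-\frac12\le\frac{d\log W}{d\log|x|}\le n-m-\frac12 .$$
Let $\Pi$ be the orthogonal projection of $L^2(dx)$ onto the closure of $\{\nabla_m\phi\}$, and put $P=|x|^m\Pi|x|^{-m}$.

**Lemma 1.** *Let $W$ be admissible and $1<r<\infty$.*

*(i) If $\mathcal K$ is a Fourier multiplier whose symbol is homogeneous of degree zero and smooth on the unit sphere, then $|x|^m\mathcal K|x|^{-m}$ is bounded in the norm $\|W\cdot\|_r$. The bound is uniform in $W$ and locally uniform in $r$. Each $PU$ is a limit in this norm of fields $D_m\phi$ with $\phi\in C_0^\infty(\mathbf R^n)$.*

*(ii) For compactly supported $\phi\in W^{m,1}(\mathbf R^n)$,*
$$\sum_{j=1}^m\|WD_j\phi\|_r\le C\|WD_m\phi\|_r,\qquad\|\omega^{1/r}(\phi-a_\phi(0))\|_r\le C\|\omega^{1/r}D_m\phi\|_r.\tag{10}$$

*Proof.* The logarithmic derivative of $|x|^{mr-n}W^r$ lies between $-n+r/2$ and $n(r-1)-r/2$. Hence this is a Muckenhoupt $A_r$ weight with controlled constant, and singular integrals are bounded with respect to it [CF]. Fields whose Fourier transform lies in $C_0^\infty(\mathbf R^n\setminus O)$ are dense in the weighted space, and $\Pi$ maps them to $m$-th gradients of Schwartz functions. This proves (i).

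On almost every ray,
$$(W|D_j\phi|)(x)\le\int_1^\infty\tau^{-j-1/2}(W|D_{j+1}\phi|)(\tau x)\,d\tau ,$$
which gives the first inequality in (10). Let $\bar\phi(t)$ be the spherical mean. Estimate $\phi-\bar\phi(t)$ by Poincaré's inequality on spheres, and $\bar\phi(t)-\bar\phi(0)$ by Hardy's inequality on the half-lines $\pm t>0$. Finally, $|a_\phi(0)-\bar\phi(0)|\le C\int|\phi-\bar\phi(0)|\,\omega\,d\sigma$. ∎

The next lemma is a weighted form of the estimate in [IS], with the same proof. Given weights $W_0,W_1$ and exponents $r_0,r_1$, put
$$W_z=W_0^{1-z}W_1^z,\qquad\frac1{r_z}=\frac{1-z}{r_0}+\frac z{r_1},\qquad\mathcal M_zU=W_z^{-1}|W_0U|^{r_0/r_z-1}W_0U,\qquad\mathcal M=\mathcal M_1 .$$

**Lemma 2.** *Let $0<\theta<1$ and $B\ge1$. Suppose that for all real $|\tau|\le1/\theta$ we have $1<r_\tau<\infty$, and that the linear operator $\mathcal T$ has norm at most $B$ with respect to $\|W_\tau\cdot\|_{r_\tau}$. Then*
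$$\|W_1(\mathcal T\mathcal MU-\mathcal M\mathcal TU)\|_{r_1}\le3B^{r_0}\,\theta\,\|W_0U\|_{r_0}^{r_0/r_1}.$$

*Proof.* Take simple functions $U,V$ with compact support in $\mathbf R^n\setminus O$ and $\|W_0U\|_{r_0}=\|V\|_{r_1'}=1$. The function
$$z\mapsto\int W_z(\mathcal T\mathcal M_zU-\mathcal M_z\mathcal TU)\cdot|V|^{r_1'(1-1/r_z)-1}V\,d\sigma$$
is holomorphic for $|z|<1/\theta$ and vanishes at $0$. By Hölder's inequality it is bounded by $2B+B^{r_0}$. Apply Schwarz's lemma at $z=1$, and conclude by duality and density. ∎

In particular, if $PU=U$ and the lemma applies to $\mathcal T=P$, then $\mathcal MU$ is within $O(\theta)$, relative to its norm, of some $D_m\phi$ with $\phi\in C_0^\infty$.

**3. Energy and flux.** In Sections 3–5 we consider compactly supported $v\in W^{m,p}(\mathbf R^n)$, $\mathcal A\in L^{p'}$ and $0\le h\in L^p$ such that
$$\mathcal A=A(x,\nabla_mv+\xi_1(x))+\xi_2(x),\qquad|\xi_1|\le h,\quad|\xi_2|\le h^{p-1},\tag{11}$$
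$$\nu(v\phi)=0\quad\text{for all }\phi\in C^\infty(\mathbf R^n),\qquad\text{where }\ \nu(\phi)=\int\mathcal A\cdot\nabla_m\phi\,dx.\tag{12}$$
In Case II the only assumption on $A$ in these sections is (7), for all $x$. Put
$$X=D_mv,\qquad Y=|x|^{m(p-1)}\mathcal A,\qquad H=|x|^mh,\qquad G=|X|+H.$$
Then $\nu(\phi)=\int Y\cdot|x|^\delta D_m\phi\,d\sigma$ and $|Y|\le C_0G^{p-1}$. Considering separately the points where $H/|X|$ is small and those where it is not, we find
$$Y\cdot X\ge Q(x,X)-\frac{|X|^p}{4\Lambda}-C_0|X|H^{p-1}\qquad\text{in Case I},\tag{13}$$
$$\big|Y-|X|^{p-2}A_0X\big|\le2\varepsilon|X|^{p-1}+C_\varepsilon H^{p-1}\qquad\text{in Case II}.\tag{14}$$

For $s\in\mathbf R$ let $a(s)=a_v(s)$ and
$$E(s)=\int\omega(t-s)G^pd\sigma,\qquad\mathcal E(s)=\int_0^\infty E(s+\tau)e^{-\delta\tau}d\tau,\qquad\mathcal F=\mathcal E^{1/(p-1)}.$$
Define $\beta(s)^p$ in the same way as $\mathcal E(s)$, with $H$ in place of $G$, and put
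$$\mathcal R=\beta\,(|a|+\beta)^{1/(p-1)}.$$
We assume that $\mathcal E$ is finite and, to exclude a trivial case, positive. We also need
$$Z=\|wX\|_q,\qquad N=\sup\{\nu(\phi):\ \phi\in C_0^\infty(\mathbf R^n),\ [D_m\phi]\le1\}.$$

The hypotheses on $A$ are invariant under translations, dilations and multiplication of $v$ by positive constants. The dilation $v\mapsto v(e^{-s}\cdot)$ shifts $X,Y,H$ in the variable $t$, and we use it to define $Z(s)$ and $N(s)$. It suffices to prove estimates at $s=0$, and we omit this argument.

We have $|E'|\le\kappa E$. Since $|\delta-\kappa|\ge\kappa/2$, we also have
$$\mathcal E'=\delta\mathcal E-E,\qquad|\mathcal E'|\le\kappa\mathcal E,\qquad\mathcal E\asymp E+\int_{B_1}(|\nabla_mv|+h)^pdx.\tag{15}$$
In Case II, $\mathcal E\asymp E$. From (10) and Hölder's inequality,
$$\|v-a\|_{W^{m,p}(B_3)}^p\le C\mathcal E,\qquad|a'|\le CZ,\qquad Z\le CE^{1/p},\qquad\|wH\|_q\le C\beta.\tag{16}$$
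For the bound on $a'$ one uses (9) in Case I and the formula $a'=-\int(x\cdot\nabla v)\,\mathfrak m\,d\sigma$ in Case II.

For $\phi\in C_0^\infty(\mathbf R^n)$ put $\phi_0=\phi-\phi(O)\chi$ in Case I and $\phi_0=\phi$ in Case II.

**Lemma 3.** *We have $|a\,\nu(\phi_0)|\le CE\,[D_m\phi]$ and $|a|N\le C\mathcal E$.*

*Proof.* In Case I, (9) gives $|\phi(O)|\le C[D_m\phi]$. In both cases
$$\sum_{j=0}^m[D_j\phi_0]\le C[D_m\phi].$$
For $j\ge1$ this follows from (10). For $j=0$ it is Hardy's inequality along rays. In Case II one integrates from infinity. In Case I one integrates from infinity for $|x|>1$, where the weight is comparable to $|x|^{\delta+\kappa}$, and from the origin for $|x|<1$, where it is comparable to $|x|^{\delta-\kappa}$.

The functions $\zeta_i=\chi_i-\chi_{i+1}$, $i\in\mathbf Z$, are supported in $\Sigma_i=\{e^{-i-1}<|x|<2e^{-i}\}$. Since $\phi_0(O)=0$ or $\delta>0$, we have $\nu(\phi_0)=\sum_i\nu(\zeta_i\phi_0)$. On an annulus, $W^{m,\ell}$ multiplies $W^{m,p}$ into itself, because $\ell>n/m\ge p$. By scaling, for every $\psi\in W^{m,p}(\Sigma_i)$,
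$$|\nu(\psi\zeta_i\phi_0)|\le C\,\omega(i)\,\|G\|_{p,\Sigma_i}^{p-1}\sum_{j=0}^m\|D_j\psi\|_{p,\Sigma_i}\,[D_m\phi].\tag{17}$$
By (12), $a\,\nu(\zeta_i\phi_0)=\nu((a-v)\zeta_i\phi_0)$. Summing (17) with $\psi=a-v$ and using (10), we get the first assertion. For the second it remains to note that $|a\,\nu(\chi)|=|\nu((v-a)\chi)|\le C\mathcal E$ by (16). ∎

The following proposition is the core of the paper.

**Proposition 1.** *For a suitable choice of $\kappa,\ell,\varepsilon$,*
$$|a'|\le C\big(N^{1/(p-1)}+\beta\big),\qquad\big|(|a|^{p'})'\big|\le C(\mathcal F+\mathcal R).\tag{18}$$
*If $\mathcal E(s)\to0$ as $s\to\infty$, then for all $s$*
$$\int_s^\infty\mathcal F\le C\Big(|a(s)|^{p'}+\mathcal F(s)+\int_s^\infty\mathcal R\Big).\tag{19}$$

By Lemma 3, the second inequality in (18) follows from the first.

**4. Proof of Proposition 1 in Case I.** Let $\Phi=\nu(\chi)$ be the flux. Since $\nabla_m\chi$ is supported in $B_2\setminus B_1$,
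$$|\Phi|\le C_0\|wG\|_q^{p-1}.\tag{20}$$
The next lemma shows that, up to an error, the mean value moves in the direction of the flux.

**Lemma 4.** *One can choose $\kappa$ and $\ell$ so that, for all small $\delta$, the inequality $\|wH\|_q^{p-1}\le\kappa Z^{p-1}$ implies*
$$Z^{p-1}\le4\Lambda N,\qquad\frac{|a|Z^p}{4\Lambda}\le c_*|a|\,\Phi a'+CEZ.\tag{21}$$

*Proof.* We may assume that $Z=1$, and we take $\ell$ and $\delta$ such that $p-q\le\kappa$. We apply Lemma 2 to $\mathcal T=P$ and $U=X$, with $(W_0,r_0)=(w,q)$ and with two choices of $(W_1,r_1)$:
$$(|x|^\delta\omega^{-1},\ \ell)\qquad\text{and}\qquad(|x|^{\delta/p},\ p).$$
For both choices, the logarithmic derivatives of the weights and the number $|1/r_1-1/r_0|$ are at most $C_0\kappa$. By Lemma 1 we may take $\theta=C_0\kappa$ and $B=C_0$. Put
$$\tilde X=|x|^{-\delta}w^q|X|^{q-p}X,\qquad\zeta=|x|^{-n/p}|wX|^{q/p-1}wX.$$
Then $[\tilde X]=\|\zeta\|_{L^p(dx)}=1$, and we obtain $\phi,\psi\in C_0^\infty$ with
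$$[\tilde X-D_m\phi]\le C_0\kappa,\qquad\|\zeta-\nabla_m\psi\|_{L^p(dx)}\le C_0\kappa .$$

By (2) and the homogeneity of $Q$,
$$\int w^q|X|^{q-p}Q(x,X)\,d\sigma=\int Q(x,\zeta)\,dx\ge\frac1\Lambda-C_0\kappa .$$
Since $\|\omega Y\|_{\ell'}\le C_0$, (13) now gives, for small $\kappa$,
$$\nu(\phi)\ge\int w^q|X|^{q-p}\,Y\cdot X\,d\sigma-C_0\kappa\ge\frac3{4\Lambda}-C_0\kappa\ge\frac1{2\Lambda}.\tag{22}$$
As $[D_m\phi]\le2$, the first inequality in (21) follows.

Next we compare $\phi(O)$ with $c_*a'=\int w^qX\cdot k\,d\sigma$. By (9),
$$\Big|\phi(O)-\int\tilde X\cdot k\,d\sigma\Big|\le C_0\kappa\,\big\||x|^{-\delta}\omega\big\|_{\ell'}\le C_0\kappa^{1/\ell}.$$
Moreover, $q$ is bounded away from $1$, so for $y\ge0$
$$|e^{\delta t}y^{1+q-p}-y|\le C_0(\delta+p-q)(1+|t|)\,e^{\delta|t|}\big(1+y^{(1+q)/2}\big).$$
Put $y=|X|$ and use Hölder's inequality for the measure $w^qd\sigma$. For fixed $\kappa$ we find that $\int|\tilde X-w^qX|\,d\sigma\to0$ as $\delta+p-q\to0$, uniformly in $X$.

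By (20), $|\Phi|\le C_0$. Choosing first $\kappa$, and then $\ell-n/m$ and $\delta$, small enough, we therefore get $|\Phi|\,|\phi(O)-c_*a'|\le1/(4\Lambda)$. Since $\nu(\phi)=\Phi\,\phi(O)+\nu(\phi_0)$, (22) gives
$$\frac1{4\Lambda}\le c_*\Phi a'+|\nu(\phi_0)|.$$
Multiply by $|a|$ and apply Lemma 3. ∎

We now fix $\kappa$ and $\ell$. Lemma 4 and (16) give $Z\le C(N^{1/(p-1)}+\beta)$, and (18) follows.

By (12), $-a\Phi=\nu((v-a)\chi)$. The field $\nabla_m((v-a)\chi)$ equals $\nabla_mv$ in $B_1$, and by (10) the integral of its $p$-th power outside $B_1$ is at most $CE$. Hence (13), (2) and (15) give
$$-a\Phi\ge c\,\mathcal E-C(E+\beta^p).\tag{23}$$

Suppose that $E\le\eta\mathcal E$ and $\mathcal R\le\eta\mathcal F$ for a small constant $\eta$. Then $\beta^p\le\eta^{p-1}\mathcal E$, so $-a\Phi\ge c\mathcal E$. By (20), $|a|^{1/(p-1)}(Z+\beta)\ge c\mathcal F$. Since $|a|^{1/(p-1)}\beta\le\eta\mathcal F$, it follows that
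$$|a|Z^{p-1}\ge c\,\mathcal E,\qquad\beta\le C\eta Z .$$
Thus Lemma 4 applies, and the last term in (21) is at most $C\eta|a|Z^p$. Therefore $\Phi a'\ge cZ^p$. Since $|\Phi|\le CZ^{p-1}$ and $a\Phi<0$, we conclude that $|a'|\ge cZ$ and $aa'<0$. Hence $(|a|^{p'})'\le-c\mathcal F$.

If our supposition fails, then $\mathcal F\le\eta^{-1}(\mathcal FE/\mathcal E+\mathcal R)$ and we use (18). So, at every $s$,
$$(|a|^{p'})'\le-c\mathcal F+C\mathcal FE/\mathcal E+C\mathcal R .$$
By (15), $\mathcal FE/\mathcal E=\delta\mathcal F-(p-1)\mathcal F'$. Choose $\varepsilon$ so that $C\delta\le c/2$. Then
$$\big(|a|^{p'}+C(p-1)\mathcal F\big)'\le-\tfrac c2\mathcal F+C\mathcal R,$$
and integration gives (19). ∎

**5. Proof of Proposition 1 in Case II.** We first show that
$$Z\le CN^{1/(p-1)}+C_\varepsilon\beta,\tag{24}$$
which implies (18). We may assume that $Z=1$ and that $\beta$ is as small as we wish in terms of $\varepsilon$.

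Apply Lemma 2 to $P$ with $(W_0,r_0)=(w,q)$, $(W_1,r_1)=(|x|^{\delta_0-\delta}\omega,\ell')$ and $\theta=C\varepsilon$. Here $\mathcal MX=|x|^{\delta-\delta_0}|X|^{p-2}X$ has norm $1$. We obtain $\psi\in C_0^\infty$ with $\|W_1(\mathcal MX-D_m\psi)\|_{\ell'}\le C\varepsilon$. By (14),
$$\Big|\nu(\phi)-\int A_0\nabla_m\psi\cdot\nabla_m\phi\,dx\Big|\le C\varepsilon\,[D_m\phi]\qquad\text{for all }\phi\in C_0^\infty .$$
By duality there is a field $U$ with $\hat U\in C_0^\infty(\mathbf R^n\setminus O)$, $[\,|x|^mU]\le1$ and $\int\nabla_m\psi\cdot U\,dx\ge1/2$. Let $\phi$ be the Schwartz solution of $L_0\phi=(-1)^m\operatorname{div}^mU$. Then $[D_m\phi]\le C$ by Lemma 1, and $\int A_0\nabla_m\psi\cdot\nabla_m\phi\,dx\ge1/2$. Cutting off $\phi$, we get $N\ge c$ for small $\varepsilon$. This proves (24).

For (19) we need (6) on a long annulus. Let $T\ge1$ and $\Psi=F(\chi-\chi_T)$. By the definition of $\mathfrak m$,
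$$\int A_0\nabla_m\phi\cdot\nabla_m\Psi\,dx=a_\phi(T)-a_\phi(0).\tag{25}$$
The following lemma is a localized form of the weighted inequality used in [M3].

**Lemma 5.** *Let $\psi=\phi-a_\phi(0)$ with $\phi\in C_0^\infty$, and put $\alpha=a_\psi(T)$ and $E_\psi(s)=\int\omega(t-s)|D_m\psi|^2d\sigma$. Then, with constants independent of $T$,*
$$\int A_0\nabla_m\psi\cdot\nabla_m(\psi\Psi)\,dx\ge\frac{\alpha^2}2+c\int_0^TE_\psi\,ds-C\big(E_\psi(0)+E_\psi(T)\big).$$

*Proof.* The function $z=\psi(\chi_{-1}-\chi_{T+1})+\alpha\chi_{T+1}$ belongs to $C_0^\infty$. It equals $\psi$ for $e^{-T}\le|x|\le2$ and equals $\alpha$ near $O$.

Let $\vartheta_j=\vartheta(t/j)$, where $\vartheta$ is smooth, equals $1$ on $(-\infty,1]$ and vanishes on $[2,\infty)$. We have $\vartheta_jL_0\vartheta_j=\frac12L_0(\vartheta_j^2-1)+O(j^{-2}|x|^{-2m})$, with the error supported in $j\le t\le2j$. Hence $\int\vartheta_jL_0\vartheta_j\cdot F\,dx\to-\frac12$. Applying (6) to $z\vartheta_j$ and letting $j\to\infty$, we get
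$$\int L_0z\cdot zF\,dx\ge\frac{\alpha^2}2+c\int_{0<t<T}|D_m\psi|^2d\sigma .$$

The left-hand side exceeds the integral in the lemma by
$$\int L_0z\cdot zF(1-\chi)\,dx+\int L_0z\cdot(z-\alpha)F\chi_T\,dx+\alpha\int L_0z\cdot F\chi_T\,dx .$$
After $m$ integrations by parts, (10) bounds the first two terms by $CE_\psi(0)$ and $CE_\psi(T)$. The third equals $\alpha\,(z(O)-a_z(T))=0$. It remains to note that
$$\int_0^T\omega(t-s)\,ds\le C\big(1_{(0,T)}(t)+\omega(t)+\omega(t-T)\big).\qquad∎$$

We claim that there are $c_1,C_1$, independent of $T$, with the following property. If $\varepsilon$ is small in terms of $T$, and $\mathcal R(0)\le\eta\mathcal F(0)$ with $\eta$ small in terms of $\varepsilon$, then
$$|a(T)|^{p'}-|a(0)|^{p'}+c_1\int_0^T\mathcal F\,ds\le C_1\big(\mathcal F(0)+\mathcal F(T)\big).\tag{26}$$

Normalize $E(0)=1$, and put
$$b=a(T)-a,\qquad\mu=\max(1,|a|)^{-1/(p-1)}.$$
Below, $o(1)$ denotes quantities that tend to zero with $\varepsilon$, for fixed $T$, uniformly in all the data. The choice of $\eta$ makes $\beta/\mu$ as small as we wish. Hence (16), (24) and Lemma 3 give $Z\le C\mu$, and so $|b|\le C_T\mu$. We estimate the two terms of the identity
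$$0=a\,\nu(\Psi)+\nu((v-a)\Psi).\tag{27}$$

On the support of $\Psi$, the field $X/\mu$ is bounded in $L^q$, and $q$ is close to $\ell'>1$. Therefore $|X/\mu|^{p-2}X/\mu=X/\mu+o(1)$ in $L^1$ there. By (14), (25) and the bound $|a|\mu^{p-1}\le1$,
$$a\,\nu(\Psi)=a\mu^{p-2}b+o(1).\tag{28}$$

For the second term, let $\mathcal T_j$, $0\le j\le m$, be the composition of $P$ with the map $D_m\phi\mapsto D_j(\phi-a_\phi(0))$. By Lemma 1, these operators are bounded in $L^r(\omega\,d\sigma)$ for $3/2\le r\le3$, and $\mathcal T_jX=D_j(v-a)$. Apply Lemma 2 with $(W_0,r_0)=(\omega^{1/p},p)$ and $(W_1,r_1)=(\omega^{1/2},2)$, so that $\mathcal M\xi=|\xi|^{p/2-1}\xi$. Approximating $P\mathcal MX$ by $D_m\phi$, we obtain a function $\psi$ as in Lemma 5 with
$$\sum_{j=0}^m\big\|\omega^{1/2}\big(\mathcal MD_j(v-a)-D_j\psi\big)\big\|_2=o(1).$$
In particular, $E_\psi=E+o(1)$ on $[0,T]$. Also $\alpha=b+o(1)$, because $\mathcal M(v-a)=v-a+o(1)$ in $L^1$ on a fixed annulus.

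By homogeneity and continuity,
$$\big||\xi|^{p-2}\xi\otimes\xi'-\mathcal M\xi\otimes\mathcal M\xi'\big|\le o(1)\,(|\xi|^p+|\xi'|^p).$$
Together with (14) and Leibniz's rule, this shows that $\nu((v-a)\Psi)$ differs by $o(1)$ from the integral in Lemma 5. Hence
$$\nu((v-a)\Psi)\ge\frac{b^2}2+c\int_0^TE\,ds-C\big(E(0)+E(T)\big)-o(1).\tag{29}$$

Next,
$$a\mu^{p-2}b+\frac{b^2}2=\frac{|a+b|^{p'}-|a|^{p'}}{p'}+o(1).$$
For bounded $a$ this holds by continuity at $p=2$. For large $|a|$ we have $a\mu^{p-2}=|a|^{p'-2}a$, and the error is at most $C_T/|a|$ by Taylor's formula. Finally, $\mathcal F\asymp E^{1/(p-1)}$, and $E^{1/(p-1)}=E+o(1)$ on $[0,T]$. Thus (27)–(29) prove (26).

Fix $T\ge4C_1/c_1$, and then fix $\varepsilon$ and $\eta$. If $\mathcal R(0)>\eta\mathcal F(0)$, then by (18) and (15) inequality (26) holds with the extra term $C\mathcal R(0)+C\int_0^T\mathcal R$ on the right. In this form it therefore holds on every interval $[s,s+T]$. Integrating over $s_1<s<s_2$ and using (15), we get
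$$(c_1T-2C_1)\int_{s_1}^{s_2}\mathcal F\le\int_{s_1}^{s_1+T}|a|^{p'}+C\Big(\mathcal F(s_1)+\mathcal F(s_2)+\int_{s_1}^\infty\mathcal R\Big).$$
Estimate the first term on the right by (18), and let $s_2\to\infty$. This gives (19). ∎

**6. Proof of Theorem 4 and of sufficiency.** By scaling we may assume $R=1$ and $M_1=1$. Integrating $m$ times in $x_1$, write $f=(-1)^m\operatorname{div}^mf_1$ with $|f_1|\le C$ in $B_3$. Take $\chi_*\in C_0^\infty(B_3)$ equal to $1$ on $B_2$, and put
$$v=\chi_*(u-g),\qquad\mathcal A=1_{B_3}\big(A(x,\nabla_mu)-f_1\big),\qquad h=1_{B_3}\big(|\nabla_m(u-v)|+|f_1|^{1/(p-1)}\big).$$
Then (11) and (12) hold, $\|h\|_{L^p}\le C$, and $h\le C$ in $B_2$. The values of $A$ for $x\notin B_3$ play no role.

Move the origin to a point $y\in B_1$. Let $s_0=0$ in Case I and $s_0=-\infty$ in Case II. Then $\beta(s)\le Ce^{-\lambda|s|}$ for $s>s_0$, where $\lambda=\kappa/p$.

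Almost every $y$ is a Lebesgue point of $v$ with $\int|\nabla_mv|^p|x-y|^{-\delta}dx<\infty$. For such $y$ the function $E$ is integrable. Hence $\mathcal E(s)\to0$ as $s\to\infty$, and $a(s)\to v(y)$ by (16). In Case I we have $|a(0)|+\mathcal F(0)\le C$, because $\omega\le2|x|^\delta$. In Case II both $a$ and $\mathcal F$ vanish at $-\infty$. Thus $K=\sup_{s>s_0}|a(s)|$ is finite, and Proposition 1 gives
$$K^{p'}+\int_{s_0}^\infty\mathcal F\le C\big(1+K^{1/(p-1)}\big).$$
It follows that
$$\operatorname*{ess\,sup}_{B_1}|u-g|\le CM_1,\qquad\int_0^\infty\mathcal F\le C.\tag{30}$$

By Fatou's lemma, the second bound also holds for the centre $O$, which we use from now on. By (15), $\mathcal F(s)\le C\int_s^\infty\mathcal F\to0$. By (16) and (30), $|a(s)|\le C$ for $s\ge0$. So Proposition 1 applies at $O$, with $\mathcal R(s)\le Ce^{-\lambda s}$ for $s\ge0$.

Since $v\in\mathring W^{m,p}(\Omega)$, the function $\chi_s\,(1-v/a(s))$ is, for $a(s)\ne0$, a limit of functions allowed in the definition of $\gamma(e^{-s})$. By (16),
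$$\gamma(e^{-s})^{1/(p-1)}|a(s)|^{p'}\le C\mathcal F(s).$$

Let $\rho=e^{-s_1}$, and for $0\le s\le s_1$ put
$$I(s)=|a(s_1)|^{p'}+\int_s^\infty\mathcal F+e^{-\lambda s}.$$
By (18) and (19), $I(s)\le C\big(|a(s)|^{p'}+\mathcal F(s)+e^{-\lambda s}\big)$. Since $\gamma$ is bounded,
$$\gamma(e^{-s})^{1/(p-1)}I(s)\le C\big(\mathcal F(s)+e^{-\lambda s}\big)\le-CI'(s).$$
As $I(0)\le C$, the number $I(s_1)$ is bounded by the right-hand side of (8).

By (15), the integral on the left of (8) is at most $CI(s_1)$. For $\rho\le2/3$, (16) gives $M_\rho^{p'}\le CI(s_1)$, and we apply the first bound in (30) at the scale $\rho$. For $\rho>2/3$, (30) itself suffices. This proves Theorem 4. ∎

In particular, (a) implies (b), and (b) obviously implies (c) and (d).

**7. Necessity.** Suppose that the integral in (5) converges. We show that (c) and (d) both fail. Constants may now depend on $p$, $\Lambda$ and the diameter of $\Omega$.

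Put $l(\rho)=1$ if $\delta>0$, and $l(\rho)=\log(1/\rho)$ if $\delta=0$. Let $\phi\in W^{m,p}$ be supported in a fixed ball, and let $\bar\phi$ be its mean over $B_{3\rho}$, where $\rho$ is small. Then
$$\|\phi-\bar\phi\|_{(\rho)}\le C\rho^{-\delta/p}\|\nabla_m\phi\|_{L^p},\qquad|\bar\phi|\le C\rho^{-\delta/p}\,l(\rho)^{1/p'}\|\nabla_m\phi\|_{L^p}.\tag{31}$$
The first bound follows from (10) with $W=|x|^{\delta/p}$ and Poincaré's inequality. The second follows from $|\bar\phi|\le C\int(|x|+\rho)^{m-n}|\nabla_m\phi|\,dx$.

Put $\gamma_0(\rho)=\rho^{-\delta}C_{m,p}(\bar B_\rho\setminus\Omega)$. Since capacity is monotone, convergence of the integral implies $\gamma_0\,l^{p-1}\to0$ as $\rho\to0$. Choose $\phi\in C_0^\infty(B_2)$ equal to $1$ near $\bar B_\rho\setminus\Omega$ and extremal for the capacity up to a constant factor and an arbitrarily small error. By (31), $|\bar\phi|\le1/2$ for small $\rho$. The function $\chi(x/\rho)(\phi-\bar\phi)/(1-\bar\phi)$ then shows that $\gamma(\rho)\le C\gamma_0(\rho)$. Hence
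$$\mathcal W(\rho):=\int_0^\rho\gamma(r)^{1/(p-1)}\frac{dr}r\to0,\qquad\gamma(\rho)\,l(\rho)^{p-1}\to0\qquad\text{as }\rho\to0.\tag{32}$$

**Lemma 6.** *Let $u$ be as in Theorem 4 with $R=1$, $f=0$, $g=0$ and $M_1\le1$, and let $a=a_{\chi_*u}$. Then the means of $u$ over $B_r$ have a limit $u^*$ as $r\to0$, and*
$$|u^*-a(s)|\le C\big(\mathcal W(2e^{-s/2})+e^{-cs}\big)^{1/p},\qquad s\ge2.\tag{33}$$

*Proof.* In this proof put $\gamma(r)=1$ for $r>1$. We estimate $N(s)$ as in Lemma 3, with a different $\psi$ in (17).

Before the dilation, the shell $\Sigma_i$ lies in $B_{r_i}$, where $r_i=2e^{-i-s}$. If $r_i\le1$, take for $\psi$ a dilated, nearly extremal function for $\gamma(r_i)$. Otherwise take $\psi=1$. In both cases $\nu(\zeta_i\phi_0)=\nu(\psi\zeta_i\phi_0)$, because $\mathcal Lu=0$ in $\Omega\cap B_3$. Similarly, $\nu(\chi)=\nu(\psi\chi)$ with the function $\psi$ for $i=0$. By (17) and the inequalities of Friedrichs and Hölder,
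$$N(s)\le C\mathcal E(s)^{1/p'}\Big(\sum_i\omega(i)\gamma(r_i)\Big)^{1/p}.$$
The sum is at most $C\sup_i\omega(i)^{1/2}\gamma(r_i)$. Therefore (18) gives
$$|a'|\le C\mathcal F^{1/p'}\Gamma^{1/p}+Ce^{-\lambda s},\qquad\Gamma(s)=\sum_ie^{-c|i|}\gamma(2e^{-i-s})^{1/(p-1)}.$$
Separating the terms with $i<-s/2$ and using the boundedness of $\gamma$, we find $\int_s^\infty\Gamma\le C(\mathcal W(2e^{-s/2})+e^{-cs})$. By (30) and Hölder's inequality, $\int_s^\infty|a'|$ is bounded by the right-hand side of (33). Since $\mathcal E\to0$, (16) shows that the means of $u$ have the same limit as $a$. ∎

The bound (33) is uniform, and $a(s)$ is a continuous linear functional of $u$. This gives the following continuity property. Let $u_i$ be solutions as in Lemma 6, with $M_1$ bounded, for $\mathcal L$ and $\Omega$ rescaled from balls $B_{3R_i}$, $R_i\le1$, to $B_3$. Then
$$u_i\rightharpoonup u\ \text{ in }W^{m,p}(B_3)\qquad\text{implies}\qquad u_i^*\to\lim_{s\to\infty}a_{\chi_*u}(s).\tag{34}$$

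*Failure of (c).* Let $u_\rho$ solve (3) with $f=0$ and $g=g_\rho=\chi(x/\rho)$. If $\psi$ is allowed in the definition of $\gamma(2\rho)$, then $g_\rho(1-\psi)\in C_0^\infty(\Omega)$. Thus $u_\rho-g_\rho\psi\in\mathring W^{m,p}(\Omega)$. Testing the equation with this function and using (1) and (2), we get
$$\|\nabla_mu_\rho\|_{L^p}^p\le C\rho^\delta\gamma(2\rho).$$
By (31) and (32), $\|u_\rho\|_{(\rho)}\to0$.

The function $u_\rho-1$ satisfies the hypotheses of Theorem 4 with $R=\rho/3$ and zero data. After rescaling, it tends to $-1$ in $W^{m,p}(B_3)$. By (34), $(u_\rho-1)^*\to-1$. Fix $\rho$ with $(u_\rho-1)^*\ne0$. Then $u_\rho$ does not tend to $g_\rho(O)=1$ at $O$.

*Failure of (d).* With this $\rho$ and $R=\rho/3$, put $z=\chi_*(x/R)(u_\rho-1)\in\mathring W^{m,p}(\Omega)$. The functional $\mathcal Lz$ vanishes on $\mathring W^{m,p}(\Omega\cap B_{2R})$.

If an element of $\mathring W^{m,p}(\Omega)$ annihilates $C_0^\infty(\Omega\setminus\bar B_R)$, it vanishes almost everywhere outside $B_R$, and so it belongs to $\mathring W^{m,p}(\Omega\cap B_{2R})$. By reflexivity and the Hahn–Banach theorem, there are $f_i\in C_0^\infty(\Omega\setminus\bar B_R)$ converging to $\mathcal Lz$ in the dual of $\mathring W^{m,p}(\Omega)$.

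The solutions $z_i$ of (3) with $f=f_i$ and $g=0$ are bounded in $\mathring W^{m,p}(\Omega)$. By Minty's lemma and uniqueness, they converge weakly to $z$. They solve the homogeneous equation in $\Omega\cap B_R$, so (34) gives $z_i^*\to z^*\ne0$. Thus (4) fails for $z_i$ when $i$ is large. Theorems 1 and 3 are proved. ∎

**8. Proof of Theorem 2.** As in the interior counterexamples of De Giorgi [DG] and Maz'ya [M1], we first choose a homogeneous function and then find an equation for it. Note that $n\ge3$. Take $m-n/p<\lambda<0$ and put
$$u=x_n^m|x|^{\lambda-m},\qquad\mu=(\lambda-m)(p-1).$$
Then $n+(\lambda-m)p>0$, and hence $n-1+\mu>0$.

Let $U^\alpha$ be the components of $\nabla_{m-1}u$. Consider tensor fields $\mathcal A^\alpha_i=\sum_j\partial_jB^\alpha_{ij}$, where the functions $B_{ij}^\alpha=-B_{ji}^\alpha$ are smooth in $\mathbf R^n\setminus O$ and homogeneous of degree $\mu+1$. Such fields satisfy $\operatorname{div}^m\mathcal A=0$ away from $O$, and
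$$\mathcal A\cdot\nabla_mu=\operatorname{div}V,\qquad V_j=\sum_{\alpha,i}B^\alpha_{ij}\partial_iU^\alpha .$$
We construct one for which $\mathcal A\cdot\nabla_mu>0$ on the closed upper hemisphere.

First take $B^\alpha=0$ except for $\alpha=(n,\dots,n)$. For this $\alpha$ let the only nonzero entries be $B_{nj}=-B_{jn}=\vartheta_0\,x_j|x'|^\mu$, $j<n$. Here $x'=(x_1,\dots,x_{n-1})$, and $\vartheta_0$ is a cut-off function, homogeneous of degree zero, equal to $1$ near $x_n=0$ and to $0$ near $x'=0$. On the equator the resulting field $\mathcal A_0$ satisfies
$$\mathcal A_0\cdot\nabla_mu=m!\,(n-1+\mu)>0 .$$

Next, the matrix $\mathcal G_{ij}=\sum_\alpha\partial_iU^\alpha\partial_jU^\alpha$ has rank at least $2$ for $x_n>0$. Indeed, by Euler's identity its kernel lies in the kernel of $\nabla_2u$. The form $\nabla_2u$ is indefinite: it equals $\lambda(\lambda-1)u|x|^{-2}>0$ on $x/|x|$, and $(\lambda-m)u|x|^{-2}<0$ on unit vectors orthogonal to $x$ and to the $x_n$-axis. Hence $(\operatorname{tr}\mathcal G)I-\mathcal G$ is invertible.

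The choice $B^\alpha_{ij}=\Xi_j\partial_iU^\alpha-\Xi_i\partial_jU^\alpha$ gives $V=((\operatorname{tr}\mathcal G)I-\mathcal G)\,\Xi$. Let $\vartheta_1\ge0$ be smooth and homogeneous of degree zero, with compact support in the open upper hemisphere. We can choose $\Xi$ so that $V=\vartheta_1|x|^{(\lambda-m)p}x$. On the unit sphere the corresponding field satisfies
$$\mathcal A_1\cdot\nabla_mu=\big(n+(\lambda-m)p\big)\vartheta_1 .$$
For a suitable $\vartheta_1$, the symmetrization $\mathcal A$ of $\mathcal A_0+\mathcal A_1$ has the required property.

On the closed upper hemisphere put $\xi=\nabla_mu$ and
$$S=(\mathcal A\cdot\xi)^{(2-p)/p}\Big(I-\frac{\xi\otimes\xi}{|\xi|^2}+\frac{\mathcal A\otimes\mathcal A}{\mathcal A\cdot\xi}\Big).$$
This matrix is continuous, symmetric and positive definite, and $(S\xi\cdot\xi)^{(p-2)/2}S\xi=\mathcal A$. Extend it as a homogeneous function of degree zero, and put $S=I$ for $x_n<0$. Then $\mathcal Lu=0$ for $x_n>0$.

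Let $\Omega=B_3\cap\{x_n>0\}$. Since $\lambda>m-n/p$, we have $\chi u\in\mathring W^{m,p}(\Omega)$. So $u$ solves (3) with $f=0$ and with any $g\in C_0^\infty(\mathbf R^n)$ that equals $(1-\chi)u$ in $B_3$. This solution is unbounded at $O$, although (5) holds. ∎

**9. Unsolved problems.** Theorem 2 uses coefficients that are discontinuous at $O$, so it leaves open the exact range of the test for the model equations.

*1. For which $n$ and $p$ does the Wiener test hold for $\Delta(|\Delta u|^{p-2}\Delta u)$?*

*2. Does it hold for $(-1)^m\operatorname{div}^m(|\nabla_mu|^{p-2}\nabla_mu)$ whenever $n-1\le mp\le n$?*
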